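\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newcommand\Rb{\mathbb R}
\newcommand\Zb{\mathbb Z}
\newcommand\Tb{\mathbb T}
\newcommand\Mc{\mathcal M}
\newcommand\Uc{\mathcal U}
\newcommand\Oc{\mathcal O}
\newcommand\Bc{\mathcal B}
\newcommand\Wc{\mathcal W}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\newcommand\dbl{\mathrm{dbl}}

\begin{document}
\begin{center}\LARGE
Sewing constraints and the dimension of the\\
moduli space of conformal field theories
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kontsevich and Soibelman conjectured that unitary two-dimensional conformal field theories form a moduli space of finite local dimension, bounded by the number of marginal fields. We prove that every compact subset of this moduli space is finite-dimensional, with an explicit local bound in terms of the fields of dimension at most two. For open-closed theories we obtain the conjectured bound: near a theory with $n$ marginal bulk fields, the bulk theory is a H\"older continuous function of $n$ real couplings. In particular, it is rigid if $n=0$. We assume neither rationality nor that nearby theories are joined by a path. The proof realises all theories near a given one as scaling limits of a single finite-parameter family of lattice models.
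\end{abstract}

\tableofcontents

\section{Introduction and Summary}

Kong, Li and Runkel showed in \cite{KLR} that the sewing constraints of a rational open-closed conformal field theory (CFT) are equivalent, at all genera, to the axioms of a Cardy algebra. Once the chiral algebra and the state spaces are fixed, these are finitely many polynomial equations in finitely many unknowns. Without a fixed rational chiral algebra there are infinitely many unknown scaling dimensions and structure constants, and nothing in the constraints visibly prevents an infinite-dimensional family of solutions.

One nevertheless expects that a unitary theory can be deformed only by its marginal fields, that is, by the finite-dimensional space $H^{1,1}$ of states of weight $(1,1)$. Kontsevich and Soibelman conjectured that unitary CFTs with central charge bounded above and spectral gap bounded below form a compact real analytic stack of finite local dimension, and that the base of the minimal versal deformation has dimension at most $\dim H^{1,1}$ \cite[Sect.\,2.1]{KS}, \cite{So}. The present paper concerns the statements about dimension.

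\medskip
Here is how our results relate to earlier work.
\begin{itemize}
\item Special classes: Finite-dimensionality is known where there is a classification, as for $c<1$ and, recently, for $c=1$ \cite{EL}. Rigidity to first order has been proved for certain vertex operator algebras, see e.g.\ \cite{LQ}.

\item Families with interfaces: Komatsu, Kusuki, Meineri and Ooguri \cite{KKMO} extract a marginal field from a family of CFTs, assuming that nearby members are joined by a conformal interface with suitable properties. This is the closest general result known to us.

\item This paper: We work with Segal's axioms \cite{Se} for unitary theories with discrete spectrum and a unique vacuum. For such a theory $T$, let $H_\Delta$ be the space of bulk fields of dimension $\Delta$, and set
\begin{equation}\label{eq:nm}
 n=\dim H^{1,1},\qquad m=\sum_{0<\Delta<2}\dim H_\Delta\,\dim H_{2-\Delta}.
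\end{equation}
If $T$ is an open-closed theory, the bulk theories of all nearby open-closed theories form a space of dimension at most $n$ (Theorem \ref{thm:oc}). If $T$ is any closed theory, with or without boundary conditions, every compact set of nearby theories has dimension at most $n+2m$, and $T$ is isolated if $n=m=0$ (Theorem \ref{thm:cl}). This is the conjectured bound whenever no two non-zero scaling dimensions add up to $2$.
\end{itemize}

We do not prove compactness or real analyticity of the moduli space, and we do not decide which marginal fields are exactly marginal. We expect that the term $2m$ can be removed.

\medskip
The main obstacle is that two nearby solutions to the sewing constraints are not, on the face of it, local perturbations of one another. Open state boundaries supply the missing locality. Following Brehm and Runkel \cite{BR} (see also \cite{CCGH}), we punch a lattice of small holes into the surface and cut between the holes. This turns $T$ into a lattice model, which we let depend on finitely many couplings $v$. If $T'$ is close to $T$, \emph{the same lattice model} is a small local perturbation of $T'$. A stable manifold argument then gives a value $v(T')$ at which its scaling limit is $T'$. Thus finitely many numbers determine $T'$. A second-order computation on the cylinder shows that only the marginal ones are needed. Closed theories are treated by the folding trick \cite{WA}.

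The picture behind this argument is Wilson's universality \cite{WK}. We implement it by a polymer renormalisation group modelled on \cite{BY,Br}, with CFT amplitudes in place of a Gaussian measure. A different rigorous renormalisation group, for tensor networks at high temperature, is developed in \cite{KR}.

\section{Unitary solutions to the sewing constraints}

\subsection{World sheets and amplitudes}

A \emph{world sheet} is a compact oriented surface $X$ whose boundary is divided, as in \cite{KLR}, into physical boundary, state circles and state intervals. It carries a conformal structure and a compatible metric. The metric is continuous, piecewise smooth, smooth along the state boundary, and a flat right angle near each end of a state interval. State boundaries are parametrised proportionally to arc length, and state circles have base points. We write $\overline X$ for $X$ with the opposite orientation.

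\begin{defn}\label{def:cft}
An \emph{open-closed CFT} $T$ consists of a real number $c$, Hilbert spaces $H$ and $H_{\rm op}$ with antiunitary involutions $\Theta$, and amplitudes $A(X)$. The vector $A(X)$ lies in the Hilbert tensor product of one $H$ for each state circle and one $H_{\rm op}$ for each state interval, and is invariant under isomorphisms of world sheets. We write $Z(X)=A(X)$ if $X$ has no state boundary. The axioms are as follows.
\begin{itemize}
\item[(A1)] Disjoint union gives the tensor product. Sewing two world sheets along state boundaries of equal lengths gives contraction with the form $(\psi,\psi')=\langle\Theta\psi,\psi'\rangle$. Moreover, $A(\overline X)=\Theta A(X)$.
\item[(A2)] Multiplying the metric by $e^{2\sigma}$, with $\sigma$ locally constant on the state boundary, multiplies $A(X)$ by
\[
\exp\frac{c}{24\pi}\Big(\int_X\big(|d\sigma|^2+2\sigma K_X\big)+2\int_{\partial X}\sigma k_X\Big),
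\]
where $K_X$ is the curvature measure and $k_X$ the geodesic curvature.
\item[(A3)] The flat cylinder of circumference $2\pi$ and length $t$ gives the operator $e^{-t(D-c/12)}$, and moving a base point acts by $e^{i\vartheta J}$. Here $D\ge0$ and $J$ are commuting self-adjoint operators. The amplitude $\Omega$ of the unit disc has norm one and spans $\ker D$.
\item[(A4)] On world sheets without physical boundary, $A$ is smooth in smooth families and has the usual Virasoro symmetry, with $D=L_0+\bar L_0$ and $J=L_0-\bar L_0$.
\item[(A5)] The disc with physical boundary has non-zero amplitude.
\end{itemize}
A \emph{closed CFT} is defined by (A1)--(A4) for world sheets without physical boundary. The closed theory underlying $T$ is its \emph{bulk} $T_{\rm cl}$.
\end{defn}

\begin{rema}\label{rem:vir}
(i) Since $e^{-tD}$ is Hilbert--Schmidt, $D$ has discrete spectrum and finite-dimensional eigenspaces $H_\Delta$. The condition $\|\Omega\|=1$ only removes the freedom to rescale $A(X)$ by an exponential of the Euler characteristic.

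(ii) We use three standard consequences of Virasoro symmetry, which may be taken as the axiom. First, $|J|\le D$. Second, a field with both weights less than $1$ is primary, i.e.\ it transforms as a tensor under conformal changes of local coordinate. For the third, given $u\in H_2$, let $o(u)$ be the operator which preserves each $H_\Delta$ and has matrix elements $\langle\psi',u(1)\psi\rangle$ there. Then $o(\theta)=D$ for some $\theta\in H_2$, namely the sum of the two stress tensors.
\end{rema}

Let $\Mc$ and $\Mc_{\rm oc}$ be the sets of isomorphism classes of closed and of open-closed CFTs. A basic \emph{neighbourhood} of $T$ is given by $\epsilon>0$ and finitely many world sheets $X$. It consists of those $T'$ for which $|c'-c|<\epsilon$ and $\|A'(X)-A(X)\|<\epsilon$ for these $X$, under some $\Theta$-compatible isometric embeddings of the state spaces into common Hilbert spaces. As $T'\to T$, the spectra and spectral projections of $(D,J)$ converge in every bounded range, because the cylinder amplitudes do.

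The next lemma shows that this is the natural topology. Its first statement goes back to Friedan and Shenker \cite{FS} and is treated in much greater generality by McNamara and Wang \cite{MW}. We include a proof for our axioms.

\begin{lemma}\label{lem:FS}
Closed CFTs with the same partition functions $Z$ are isomorphic. The topology of $\Mc$ is that of pointwise convergence of $Z$.
\end{lemma}
\begin{proof}
The tori determine $c$ and the spectrum of $D$. Let $P$ project onto the dimensions below some cutoff. It is a Hilbert--Schmidt limit of polynomials in $e^{-D}$ without constant term. Hence $Z$ determines every complete contraction of the real and imaginary parts of the truncated amplitudes $(P\otimes\dots\otimes P)A(X)$. Such contractions generate the invariants of the orthogonal group, and these separate real orbits. The truncated amplitudes of two theories with the same $Z$ are therefore related by an orthogonal map, which intertwines $D$. Removing the cutoff, by compactness of the orthogonal groups of the $H_\Delta$, gives an isomorphism.

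Now suppose $Z_j\to Z$ pointwise. Then $c_j\to c$ and $\mathrm{tr}\,e^{-tD_j}\to\mathrm{tr}\,e^{-tD}$. Embed each $H_j$ in $\ell^2$ by an ordered real eigenbasis. The squared norm of $A_j(X)$ is a partition function, so along a subnet all $A_j(X)$ have weak limits $A_\infty(X)$. After attaching cylinders of length $t$ to all boundaries, the convergence is in norm. Letting $t\to0$ gives $\|A_\infty(X)\|=\|A(X)\|=\lim\|A_j(X)\|$, so $A_j(X)\to A_\infty(X)$ in norm. Thus $A_\infty$ obeys (A1)--(A3), which is all the first paragraph used, and is isomorphic to $A$. The converse is immediate.
\end{proof}

\subsection{Observables}

For a region $U$ bounded by state circles, let $\Oc(U)$ be the Hilbert space of its boundary. Its elements are \emph{observables}, and $1=A(U)$ is the trivial one. If $U_1,\dots,U_k$ are disjoint and lie in the interior of $U$, contraction with $A(U\setminus\bigcup U_i)$ defines a product $F_1\cdots F_k\in\Oc(U)$ of observables $F_i\in\Oc(U_i)$. It is associative by (A1), and
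\begin{equation}\label{eq:prod}
 \|F_1\cdots F_k\|\le\big\|A\big(U\setminus\textstyle\bigcup U_i\big)\big\|\;\prod\|F_i\| .
\end{equation}
On a closed surface $\Sigma$ the product is a number $Z_\Sigma(F_1\cdots F_k)$. Isometries act on observables, antilinearly if they reverse orientation. Under a conformal change of metric we rescale $\Oc(U)$ by the same factor as $A(U)$.

For a round disc this identifies $\Oc$ with $H$ and $1$ with $\Omega$. The inclusion of concentric discs of radii $t<t'$ acts by $(t/t')^D$. For $\psi\in H_\Delta$, the \emph{field} $\psi(x)$ is the observable $t^{-\Delta}\psi$ in the disc of radius $t$ around $x$.

Let $\langle\,\cdot\,\rangle_a$ be the normalised expectation on the cylinder $\mathbb C/a\Zb$ with the vacuum at both ends, and let $\langle\,\cdot\,\rangle_\infty$ be that on the plane.

\begin{lemma}\label{lem:disc}
(i) In the unit disc, $\psi(x)$ equals $\psi$ plus components of dimension greater than $\Delta$.

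(ii) If $F$ is an observable in a disc of radius $t\le a/10$, then
$|\langle F\rangle_a-\langle F\rangle_\infty|\le C(t/a)^2\|F\|$.
\end{lemma}
\begin{proof}
(i) The $H_{\Delta'}$-component of $\psi(x)$ is homogeneous of degree $\Delta'-\Delta$ in $x$ and continuous at $0$. So it vanishes for $\Delta'<\Delta$ and is constant for $\Delta'=\Delta$.

(ii) Rescale the disc to radius one and put $S=(\pi t/a)^2$. The map $z\mapsto\tan(\sqrt S z)/\sqrt S$ identifies the capped cylinder with the sphere. Near the disc it depends smoothly on $S$, including at $S=0$. By (A4), so does the amplitude of the complement of the disc.
\end{proof}

\subsection{Tiled surfaces}

A \emph{tiled surface} is a connected finite cover $\Sigma$ of a torus $\Rb^2/(a\Zb\times b\Zb)$, with integers $a,b\ge5$, whose ramification points are simple and lie over centres of unit squares. Its \emph{cells} are the closures of the components of the preimages of the open unit squares. A cell is either a square (\emph{regular}) or a branched double cover of a square (\emph{special}). We write $|\Sigma|$ for the number of cells. In genus $g$ there are $2g-2$ special cells. We use the flat metric, smoothed in a fixed rotationally symmetric way within distance $1/100$ of each cone point.

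Tiled surfaces are dense in the moduli space of curves of each genus $g\ge1$. Indeed, every curve has an abelian differential with simple zeros, and its relative periods can be made rational by a small deformation.

The next estimate is a relative of the chessboard estimates of \cite{FILS}.

\begin{lemma}\label{lem:stab}
Let $Y$ be a world sheet embedded isometrically in a tiled surface. Consider either the grid of cell sides or its dual. Suppose that $Y$ is flat near the grid, that the grid misses the physical boundary, and that it crosses the state boundary only at right angles in straight parts. If $Y$ meets $N$ faces of the grid, each in one of a fixed finite list of patterns, then $\|A(Y)\|\le C^N$. The constant $C$ depends on the list and is uniform in a neighbourhood of $T$.
\end{lemma}
\begin{proof}
A contraction of two tensors has norm at most the product of their norms. Hence a partition function is bounded by the product of the norms of the pieces in any decomposition in which no piece is sewn to itself. Also $\|A(Y)\|^2=Z(\dbl\,Y)$, where $\dbl$ is the double along the state boundary.

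The horizontal grid lines cut $\dbl\,Y$ along circles into pieces $Y_i$, one for each row. The vertical lines cut each $\dbl\,Y_i$ into pieces $Y_f$, one for each face $f$, made of four copies of $Y\cap f$. Thus
\[
\|A(Y)\|^4\le\prod_iZ(\dbl\,Y_i)\le\prod_f\|A(Y_f)\| ,
\]
and only finitely many world sheets occur among the $Y_f$.
\end{proof}

Fix a tiled surface $\Sigma_2$ of genus two which is the double of a pair of pants, for instance a suitable double cover of a torus branched at two mirror points. Then $Z(\Sigma_2)>0$ in every theory. For closed theories put
\begin{equation}\label{eq:d}
 z_T(\Sigma)=\frac{Z(\Sigma)}{Z(\Sigma_2)^{g-1}},\qquad
 d(T,T')=\sup_{\Sigma\ \rm tiled}e^{-|\Sigma|^2}\,|z_T(\Sigma)-z_{T'}(\Sigma)| .
\end{equation}
By Lemma \ref{lem:stab}, $d$ is finite and continuous on $\Mc\times\Mc$. It is also a metric. If $d(T,T')=0$, the tori give $c=c'$, and density gives $Z'=b^{g-1}Z$ in all genera $g\ge1$ for some $b>0$. Joining two rectangular tori by a long tube shows that $b=1$. In genus zero $Z$ is fixed by (A2) and (A3), so Lemma \ref{lem:FS} applies. In particular, $d$ induces the topology of every compact subset of $\Mc$.

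\subsection{The dimension of the moduli space}

We can now state the main results. The numbers $n$ and $m$ are those of \eqref{eq:nm}, and $\dim$ of a topological space means covering dimension.

\begin{thm}\label{thm:oc}
Let $T$ be an open-closed CFT and $0<\alpha<1$. There are a neighbourhood $\Uc\subset\Mc_{\rm oc}$ of $T$, a bounded map $\mu:\Uc\to\Rb^n$ and a constant $C$ such that
\begin{equation}\label{eq:holder}
 d(T'_{\rm cl},T''_{\rm cl})\le C\,|\mu(T')-\mu(T'')|^\alpha\qquad\text{for all }T',T''\in\Uc .
\end{equation}
Consequently, for $\Uc$ small enough, the metric space $\{T'_{\rm cl}:T'\in\Uc\}$ has dimension at most $n$. If $n=0$, then $T'_{\rm cl}\cong T_{\rm cl}$ for all $T'\in\Uc$.
\end{thm}

\begin{thm}\label{thm:cl}
Every closed CFT $T$ has a neighbourhood in $\Mc$ all of whose compact subsets have dimension at most $n+2m$. Hence every compact subset of $\Mc$ is finite-dimensional. If $n=m=0$, then $T$ is an isolated point of $\Mc$.
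\end{thm}

Both theorems are proved in Section \ref{sec:proofs}. The central charge is not held fixed in either of them. The map $\mu$ depends on choices, and we do not claim that it is continuous.

\section{Renormalisation and lattice models}\label{sec:rg}

We fix an open-closed CFT $T$. Primes refer to a nearby theory $T'$, and all constants are uniform in $T'$. Choose $0<\gamma<1/3$ such that $D$ has no eigenvalue in $(0,3\gamma]\cup(2,2+3\gamma]$. Let $V$ be the real vector space of $\Theta$-invariant states with $J=0$ and $D\le2+\gamma$. For $T'$ near $T$ we identify $V'$ with $V$ by orthogonal projection.

\subsection{Polymer activities}

A \emph{polymer} $X$ is a non-empty connected union of closed cells in a tiled surface, and $|X|$ is its number of cells. Let $X^{(t)}$ be its $t$-neighbourhood in the maximum norm, with the corners slightly rounded in a fixed smooth and symmetric way. Put $X^+=X^{(1/8)}$. Disjoint polymers have disjoint neighbourhoods $X^+$.

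An \emph{activity} $K$ for $T'$ assigns to every polymer an observable $K(X)\in\Oc'(X^+)$, compatibly with all cell-preserving isometries between the regions $X^+$. For $\Gamma>1$, let $\Bc'$ be the real Banach space of activities with finite norm
\[
 \|K\|_\Gamma=\sup_X\Gamma^{|X|-1}\|K(X)\| .
\]
The perturbed partition function is
\begin{equation}\label{eq:ZK}
 Z'(K;\Sigma)=\sum_{\{X_1,\dots,X_k\}\ \rm disjoint}Z'_\Sigma\big(K(X_1)\cdots K(X_k)\big),
\end{equation}
where $k=0$ is allowed. A family of disjoint polymers is determined by its union, so there are at most $2^{|\Sigma|}$ terms. By \eqref{eq:prod} and Lemma \ref{lem:stab}, $Z'(K;\Sigma)$ is Lipschitz on the unit ball with constant $C^{|\Sigma|}$.

We regard $v\in V$ as the activity which inserts $v$ at the centre of a regular cell and vanishes on all other polymers. For odd $L$, let $\Sigma^L$ be the tiled surface obtained by dilating $\Sigma$ by $L$. Its cells are called \emph{fine}, and those of $\Sigma$ \emph{coarse}.

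\subsection{The renormalisation map}

\begin{thm}\label{thm:rg}
There are an odd integer $L$, a number $\kappa>0$, a decomposition $V=V_u\oplus V_c$ in which $V_c$ is the real part of $H^{1,1}$, a norm $|u+w|=\max(|u|,|w|)$ on $V$, and a linear map $\Lambda$ preserving both summands, with
\[
 |\Lambda u|\ge(1+2\kappa)|u|\quad(u\in V_u),\qquad \Lambda w=w\quad(w\in V_c),
\]
for which the following holds. Let $\eta>0$, let $\Gamma$ be large enough, and then let $\eps>0$ be small enough. For all $T'$ near $T$ there are a splitting $\Bc'=V\oplus\mathcal S'$, a norm $\|(v,s)\|=\max(|v|,|s|)$ uniformly equivalent to $\|\cdot\|_\Gamma$, and an analytic map $R$ from the $\eps$-ball to $\Bc'$, with $R(0)=0$, such that:
\begin{itemize}
\item[(a)] $Z'(RK;\Sigma)=b(K)^{g-1}Z'(K;\Sigma^L)$, where $b(K)>0$ is independent of $\Sigma$;
\item[(b)] for $K=(v,s)$ we have $RK=(\Lambda v+f_1(K),\,f_2(K))$, where $f_1$ has Lipschitz constant at most $\eta$ and $f_2$ at most $1/4$.
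\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: definition of $R$.} Assume $\ell=\lfloor L/16\rfloor\ge24$. A \emph{particle} is a fine polymer $X$ with a marked cell, and its weight is $K(X)/|X|$. Its \emph{label} is a coarse polymer. If $|X|\le\ell$, the label is the coarse cell containing the mark. Otherwise it is the union of the coarse cells containing a cell of $X$.

For each special coarse cell we also allow one \emph{scalar particle}, with that cell as label and with weight $-\zeta(K)$. Here $\zeta(K)\in\Rb$ is the vacuum coefficient of the value of $K$ on a special cell, viewed in the round disc of radius one about the cone point.

For a coarse polymer $U$, consider all sets of particles whose fine polymers are disjoint and whose labels have union $U$. Define $(RK)(U)$ as the sum, over these sets, of the products of the weights, transported to the metric of $\Sigma$.

A particle lies within coarse distance $1/16$ of its label. Hence this product lies in $\Oc'(U^+)$, and particles with disjoint labels are automatically disjoint. Grouping particles by the components of the union of their labels turns $(1-\zeta)^{2g-2}Z'(K;\Sigma^L)$ into $Z'(RK;\Sigma)$, up to the factor from (A2). That factor is a product of equal contributions from the cone points. This proves (a).

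\smallskip
\emph{Step 2: polymers with several cells.} If $|X|\ge2$, the label of $X$ has at most $|X|/2$ cells. This is clear for $|X|\le\ell$. Otherwise, cover $X$ by a walk of fewer than $2|X|$ cells and cut it into at most $3|X|/\ell$ segments of at most $\ell$ cells. Each segment uses at most four coarse cells, and $12/\ell\le1/2$.

In this step $C$ may depend on $L$ but not on $\Gamma$. The constant in \eqref{eq:prod} for any term of $(RK)(U)$ is at most $C^{|U|}$. To see this, let $W$ consist of the fine cells within $\ell+1$ steps of $U$. Apply Lemma \ref{lem:stab} to $W^+\setminus\bigcup X_i^+$ with the fine grid, and to $U^+\setminus W^+$ with the coarse grid. The factor from (A2) obeys the same bound. So does the number of terms, once the factors $1/|X_i|$ are used to sum over the marks.

Consider terms with $k$ particles, of sizes $n_i$ and labels $U_i$, where scalar particles have size one. Since $|U|\le\sum|U_i|$, they contribute to $\|RK\|_\Gamma$ at most
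\[
 \Gamma^{-1}\sup\ \prod_{i=1}^k(C\Gamma)^{|U_i|}\,\Gamma^{1-n_i}\,\|K\|_\Gamma .
\]
The coefficient of $\|K\|_\Gamma$ in the $i$th factor is $C\Gamma$ if $n_i=1$. If $n_i\ge2$ and $\Gamma\ge C$, it is at most $\Gamma(C/\Gamma)^{n_i/2}\le C$. Hence $R=\sum_{k\ge1}R_k$, where $R_k$ is $k$-linear of norm at most $(C\Gamma)^k$. Moreover, $R_1$ has norm at most $C/\Gamma$ on activities which vanish on single cells.

\smallskip
\emph{Step 3: single cells.} Here $C$ is independent of $L$, but the neighbourhood of $T$ may depend on $L$. The map $R_1$ preserves the activities supported on single cells. Such an activity is a pair $(\phi,\phi^*)$ of values on a regular and a special cell. Let $\loc\,\phi$ be the projection to $D'\le2+\gamma$ of the image of $\phi$ in the unit disc. By the symmetry of the square it is $\Theta$-invariant and has spins in $4\Zb$. Since $|J|\le D$, it lies in $V$.

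On a regular coarse cell $B$ the new value is $\sum_x\phi_x$, summed over the $L^2$ fine cells. By Lemma \ref{lem:disc}\,(i),
\[
 \loc\sum_x\phi_x=\Lambda'\,\loc\,\phi ,
\]
where $\Lambda'$ sends a field of dimension $\Delta$ to $L^{2-\Delta}$ times itself plus fields of higher dimension. Let $\Lambda$ be this map for $T$. It is the identity on $V_c$, and its other eigenvalues exceed one. This gives $V_u$, $\kappa$ and the norm on $V$. Clearly $\Lambda'\to\Lambda$ as $T'\to T$.

Suppose $\loc\,\phi=0$. Then $\phi_x$ has norm at most $CL^{-2-2\gamma}\|\phi\|$ in the disc of coarse radius $1/10$ around $x$. The inclusions of these discs into $B^+$ are uniformly bounded for $T$ by (A4), and hence, for the finitely many $x$ in question, for nearby $T'$. Therefore $\|\sum_x\phi_x\|\le CL^{-2\gamma}\|\phi\|$.

On a special coarse cell the new value is $\phi^*-\zeta\cdot1+\sum_x\phi_x$. A conformal coordinate at the cone point is $\sqrt z$, so enlarging a disc by a factor $L$ acts by $L^{-D'/2}$. As $\phi^*-\zeta\cdot1$ has no vacuum component, its image has norm at most $CL^{-\gamma}\|\phi^*\|$. We fix $L$ so that both contraction constants are at most $1/8$.

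\smallskip
\emph{Step 4: the norm.} Split $K=(v,s)$ with $v=\loc\,\phi$ and $s=K-v$. Define $|s|$ like $\|s\|_\Gamma$, but give the values on regular and special cells weights $\lambda_1$ and $\lambda_2$. On single cells $R_1$ is triangular. We can therefore choose $\lambda_2\ll\lambda_1\ll1$, independently of $\Gamma$, so that its off-diagonal part has norm at most $1/16$. By Step 2, the rest of $R_1$ is as small as we wish for large $\Gamma$. The same then holds for the Lipschitz constant of $R-R_1$ on a small ball. Absorbing $\Lambda'-\Lambda$ into $f_1$ proves (b).
\end{proof}

From now on $\eta<\min(\kappa/2,1/4)$. We take $\eps$ so small that $|Z'(K;\Sigma_2)|\ge Z(\Sigma_2)/2$ on the $\eps$-ball. Then
$z'(K;\Sigma)=Z'(K;\Sigma)/Z'(K;\Sigma_2)^{g-1}$
is Lipschitz there with constant $C^{|\Sigma|}$.

\subsection{One family of lattice models for all nearby theories}

Let $Q$ be the square $[-1,1]^2$ with rounded corners, and let $r<1/100$. Remove a hole $rQ$ around every vertex of a tiled surface and make its boundary physical. Each cell becomes a world sheet with four or eight state intervals.

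A hole is an observable in the square $Q/20$ around its vertex. It comes from a fixed vector in the disc of radius $2r$, whose vacuum coefficient is real and, by (A5), non-zero. So it has the form $\beta(1+\varphi)$ with $\beta\ne0$ and $\|\varphi\|\le Cr^{\gamma}$. Using the amplitudes of $T$, define
\[
 \tau(v)=\beta^{-1}A(\text{regular cell with }1+v\text{ at its centre}),\qquad
 \tau^*=\beta^{-2}A(\text{special cell}).
\]
Contracting these tensors along the sides of all cells gives a number $\mathcal Z(v;\Sigma)$. Put
\[
 z_k(v;\Sigma)=\mathcal Z\big(v;\Sigma^{L^k}\big)\big/\mathcal Z\big(v;\Sigma_2^{L^k}\big)^{g-1}.
\]
These quantities depend on $T$ and $r$, but not on $T'$.

\begin{prop}\label{prop:lat}
For every small $\delta>0$ there are $r>0$ and a neighbourhood $\Uc_\delta$ of $T$ such that the following holds for $T'\in\Uc_\delta$, with $C$ independent of $\delta$.
\begin{itemize}
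\item[(i)] For $|v|\le2\delta$ there is an activity $K'(v)=v+e'(v)$ for $T'$ with $\mathcal Z(v;\Sigma)=Z'(K'(v);\Sigma)$ for all $\Sigma$. The map $e'$ is bounded by $C\delta^2$ and has Lipschitz constant at most $C\delta$.
\item[(ii)] There is $v(T')\in V$ with $|v(T')|\le2\delta$ such that $\|R^kK'(v(T'))\|\le2^{-k}\delta$ for all $k\ge0$. Consequently,
\begin{equation}\label{eq:limit}
 \big|z_k(v(T');\Sigma)-z_{T'}(\Sigma)\big|\le C^{|\Sigma|}\,2^{-k}\delta .
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(i) Write $\tau(v)=\tau'(v)+\xi(v)$ and $\tau^*=\tau^{*\prime}+\xi^*$. The differences have the symmetries of their cells, and $\xi(v)$ is affine in $v$. For fixed $r$ they tend to zero as $T'\to T$.

Expand the contraction as a sum over the set $M$ of cells carrying a difference. The remaining cells sew together to a world sheet in $T'$. At each vertex not belonging to $M$, expand the normalised hole as $1+\varphi'$. At the centre of each regular cell outside $M$, expand $1+v$. A term is now a set of items of three kinds: cells of $M$, insertions of $v$, and insertions of $\varphi'$. Label an item of the first two kinds by its cell, and one of the third kind by the four cells around its vertex. Let $K'(v)(X)$ be the sum of the terms whose labels have union $X$. Grouping items into components gives $\mathcal Z(v;\Sigma)=Z'(K'(v);\Sigma)$.

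To estimate a term, remove from $M^{(1/16)}$ the cells of $M$ and the holes at their vertices. Lemma \ref{lem:stab}, with the dual grid, bounds the amplitude of the resulting world sheet by $C_r^{|M|}$. Contracting it with the differences, and including the powers of $\beta'$, gives an observable in $M^{(1/16)}$ of norm at most $(C_r\|\xi\|)^{|M|}$. Here $\|\xi\|$ bounds both kinds of difference.

The other items are observables in copies of $Q/20$, disjoint from each other and from $M^{(1/16)}$. By Lemma \ref{lem:stab} with the cell grid, forming the product in $X^+$ costs a factor $C^{|X|}$, where now $C$ is \emph{independent of $r$}. There are at most $C^{|X|}$ terms, and each has at least $|X|/4$ items. The only term not containing $\varphi'$, $\xi$ or two factors $v$ is the activity $v$ itself. Hence
\[
 \|K'(v)-v\|\le C\big(|v|^2+r^\gamma+C_r\|\xi\|\big)
\]
whenever the right-hand side is small, also for complex $v$. Choose first $r$ and then $\Uc_\delta$ so that the last two terms in the bracket are at most $\delta^2$. Cauchy's estimate gives the Lipschitz bound.

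(ii) By (i), the image of $K'$ contains a graph $s=G(v_0)$ over $|v_0|\le\delta$, with $|G|\le\delta$ and Lipschitz constant at most $1/4$. For a sequence $K_k=(v_k,s_k)$ consider the equations
\[
 v_k=-\sum_{j\ge k}\Lambda^{k-j-1}f_1(K_j),\qquad s_0=G(v_0),\qquad s_{k+1}=f_2(K_k).
\]
Since $\|\Lambda^{-1}\|\le1$, their right-hand sides map the ball $\sup_k2^k\|K_k\|\le\delta$ to itself, with Lipschitz constant at most $1/2$. The fixed point is a trajectory of $R$ starting at some $K'(v)$, and we set $v(T')=v$. Finally, Theorem \ref{thm:rg}\,(a) gives
\begin{equation}\label{eq:zk}
 z_k(v;\Sigma)=z'(R^kK'(v);\Sigma)
\end{equation}
for any $v$ whose trajectory stays in the $\eps$-ball up to step $k$. This implies \eqref{eq:limit}.
\end{proof}

\begin{rema}
By \eqref{eq:limit}, the vector $v(T')\in V$ already determines $T'_{\rm cl}$. What remains is to eliminate its component in $V_u$.
\end{rema}

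\section{Proofs of Theorems \ref{thm:oc} and \ref{thm:cl}}\label{sec:proofs}

We need to know that a flow out of $T$ in a relevant direction changes some torus partition function. The proof of this fact is a separate computation and is given in Appendix \ref{app}.

\begin{prop}\label{prop:vis}
Let $\Gamma$ be large enough. Suppose that $K^{(0)},K^{(1)},\dots$ are non-zero activities for $T$ in the $\eps$-ball, with
\[
 RK^{(i+1)}=K^{(i)},\qquad (1+\kappa)\|K^{(i+1)}\|\le\|K^{(i)}\| .
\]
Then $Z(K^{(i)};\Sigma)\ne Z(\Sigma)$ for some $i$ and some rectangular tiled torus $\Sigma$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:oc}}

Choose $\eta$ so small that $\log2/\log(2+2\eta)\ge\alpha$, and let $C_1$ be a Lipschitz constant for $R$. Define $\mu(T')$ to be the $V_c$-component of $v(T')$.

Given $T',T''\in\Uc_\delta$, we follow both lattice models with the renormalisation map of $T'$. Put
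\[
 K_k=R^kK'(v(T')),\qquad\widetilde K_k=R^kK'(v(T'')),
\]
and write $Y_k=\widetilde K_k-K_k=(u_k,w_k,s_k)\in V_u\oplus V_c\oplus\mathcal S'$. For small $\delta$ we have $\|Y_0\|\le5\delta$. Call $Y_k$ \emph{unstable} if $|u_k|>\max(|w_k|,|s_k|)$. By Theorem \ref{thm:rg}\,(b), if $Y_k$ is unstable then so is $Y_{k+1}$, and
\begin{equation}\label{eq:cone}
 (1+\kappa)\|Y_k\|\le\|Y_{k+1}\|\le C_1\|Y_k\| .
\end{equation}

\smallskip
\noindent\emph{Claim.} For some small $\delta$ and some neighbourhood $\Uc\subset\Uc_\delta$ of $T$, the following holds for all $T',T''\in\Uc$. If $\|Y_j\|\le\sqrt\delta$ for all $j\le k$, then $Y_k$ is not unstable.

\smallskip
Otherwise there is a sequence of counterexamples with $\delta\to0$, along which $T'$ and $T''$ converge to $T$ on the countably many world sheets used to define activities, $R$ and \eqref{eq:ZK}. By \eqref{eq:cone}, each counterexample has a first time $k_*$ with $\eps/(2C_1)\le\|Y_{k_*}\|\le\eps/2$, and $k_*-k\to\infty$.

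Project the values of $\widetilde K_{k_*-i}$ to the state spaces of $T$. By a diagonal argument we may assume that they converge weakly, for every $i$ and every polymer, to an activity $K^{(i)}$. Each value of $R$, and each sum \eqref{eq:ZK}, is a finite sum of contractions of tensor products of such values with amplitudes which converge in norm. These expressions therefore pass to the limit, and $RK^{(i+1)}=K^{(i)}$.

Now $K_{k_*-i}\to0$, the $V$-components converge, and weak limits do not increase norms. Hence $\|K^{(i)}\|=\lim|u_{k_*-i}|$. By \eqref{eq:cone}, the $K^{(i)}$ satisfy the hypotheses of Proposition \ref{prop:vis}. But on a torus, \eqref{eq:zk} for $T'$ and \eqref{eq:limit} for $T''$ give
\[
 Z'(\widetilde K_j;\Sigma)=z_j(v(T'');\Sigma)=Z''(\Sigma)+O(\delta),
\]
uniformly in $j\le k_*$. So $Z(K^{(i)};\Sigma)=Z(\Sigma)$ for all $i$ and all tori. This contradiction proves the claim.

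\smallskip
The claim for $k=0$ gives $\|Y_0\|=\max(|w_0|,|s_0|)$. By Proposition \ref{prop:lat}\,(i), $Y_0$ differs from $v(T'')-v(T')$ by at most $C\delta$ times the norm of the latter. It follows that
\begin{equation}\label{eq:Y0}
 \|Y_0\|\le2\,|\mu(T'')-\mu(T')| .
\end{equation}
Next, suppose $\|Y_j\|\le5\delta$ for $j\le k$. Then $\|Y_{k+1}\|\le5C_1\delta\le\sqrt\delta$, so $Y_{k+1}$ is not unstable, and
\[
 \|Y_{k+1}\|=\max(|w_{k+1}|,|s_{k+1}|)\le(1+\eta)\|Y_k\| .
\]
Put $x=\|Y_0\|/(5\delta)\le1$. As long as $(1+\eta)^kx\le1$, induction and \eqref{eq:limit}, \eqref{eq:zk} give
\[
 |z_{T'}(\Sigma)-z_{T''}(\Sigma)|\le C^{|\Sigma|}\big(2^{-k}+(1+\eta)^kx\big).
\]
Take the largest $k$ with $(2+2\eta)^kx\le1$, or let $k\to\infty$ if $x=0$. The right-hand side is then at most $4C^{|\Sigma|}x^\alpha$. Together with \eqref{eq:Y0} this proves \eqref{eq:holder}.

By \eqref{eq:holder}, the space of bulk theories has Hausdorff dimension at most $n/\alpha$. The covering dimension of a separable metric space is at most its Hausdorff dimension \cite[Ch.\,VII]{HW}. Choosing $\alpha>n/(n+1)$ completes the proof. \qed

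\subsection{Proof of Theorem \ref{thm:cl}}

\subsubsection*{Folding}

A closed CFT $T$ defines an open-closed CFT $\Tb$, whose amplitude on $X$ is $A(\widetilde X)$, where $\widetilde X$ is the double of $X$ along its physical boundary. The closed state space is $H\otimes H$ and the open one is $H$. As base point of a doubled interval we take the midpoint of its first copy. Axiom (A5) holds because the double of a disc is a sphere. The bulk of $\Tb$ is $T\otimes\overline T$.

The reflection of $\widetilde X$ shows that all amplitudes of $\Tb$ are fixed by the antiunitary involution $\iota$ given by $\psi\otimes\psi'\mapsto\Theta\psi'\otimes\Theta\psi$ on closed states and by $\Theta e^{i\pi J}$ on open states. If $T'$ is close to $T$, then $\Tb'$ is close to $\Tb$. The embeddings can be chosen to respect $\iota$, by placing states of even and odd spin in separate copies of the ambient space.

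All constructions above then commute with $\iota$, so the proof of Theorem \ref{thm:oc} can be run with $\iota$-invariant activities. This replaces $V_c$ by its subspace of symmetric tensors, which has dimension at most $n+m$. Writing $\pi(T')=T'\otimes\overline{T'}$, we obtain a neighbourhood $\Uc\subset\Mc$ of $T$ with
\begin{equation}\label{eq:base}
 \dim(\pi(\Uc),d)\le n+m ,
\end{equation}
and $\pi(\Uc)$ is a point if $n=m=0$. Since the low spectrum varies continuously, we may also assume $m(T')\le m$ on $\Uc$.

\subsubsection*{The fibres of $\pi$}

Fix a theory in $\pi(\Uc)$, with state space $\mathbb H$, dilation operator $\mathbb D$ and automorphism group $\mathcal G$. The group $\mathcal G$ is compact, being closed in the product of the orthogonal groups of the $\mathbb H_\Delta$. Let $\Phi\subset\Uc$ be the fibre over this theory. Give the finite-dimensional real space $\Wc=\{o(u):u\in\mathbb H_2,\ \Theta u=u\}$ a $\mathcal G$-invariant Euclidean norm.

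For $T'\in\Phi$, any isomorphism $H'\otimes H'\to\mathbb H$ of theories carries $1\otimes D'$ to an operator $E$. It lies in $\Wc$ by Remark \ref{rem:vir}\,(ii), since reflection allows $\theta$ to be taken $\Theta$-invariant. Let $\mathcal F\subset\Wc$ be the set of all these operators. We obtain a map $\Phi\to\mathcal F/\mathcal G$.

This map is injective. Indeed, $\ker E$ is the image of $H'\otimes\Omega$. Projecting a genus-zero amplitude to $\ker E$ on every leg gives $A'(X)$ times a positive number depending only on $X$ and the central charge. Genus-zero amplitudes determine $T'$ by sewing.

The map is also continuous. If $T_j\to T'$ in $\Phi$, then along a subnet the chosen isomorphisms converge on each finite-dimensional eigenspace. Their limit is an isomorphism for $T'$, and the operators $E_j$ converge to the corresponding $E$.

We next bound the dimension of $\mathcal F$. Let $E_j\ne E_j'$ both tend to $E$ in $\mathcal F$, and let $w$ be a limit of $(E_j-E_j')/\|E_j-E_j'\|$. Denote the kernel projections by $p_j,p_j',p$. The non-zero eigenvalues of all these operators are bounded below by the spectral gap of $\mathbb D$, so $p_j,p_j'\to p$ on each $\mathbb H_\Delta$. From $p_j(E_j-E_j')p_j'=0$ we get $pwp=0$. In the same way $qwq=0$, where $q$ projects onto $\ker(\mathbb D-E)$.

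Let $\Wc_E\subset\Wc$ be the subspace defined by these two equations. In the factorisation belonging to $E$,
\[
 \mathbb H_2=(H'_2\otimes\Omega)\oplus(\Omega\otimes H'_2)\oplus\bigoplus_{0<\Delta<2}H'_\Delta\otimes H'_{2-\Delta}.
\]
The first two summands give operators $w_1\otimes1+1\otimes w_2$, with $w_i\Omega=0$ by Lemma \ref{lem:disc}\,(i). Such an operator lies in $\Wc_E$ only if $w_1=w_2=0$. Hence $\dim\Wc_E\le m$.

All limits of secants at $E$ lie in $\Wc_E$, so orthogonal projection to $\Wc_E$ is bi-Lipschitz on a neighbourhood of $E$ in $\mathcal F$. Thus $\mathcal F$, and with it its Lipschitz image $\mathcal F/\mathcal G$, has Hausdorff dimension at most $m$. Every compact subset of $\Phi$ embeds in $\mathcal F/\mathcal G$, and so has dimension at most $m$.

\subsubsection*{Conclusion}

For a continuous map between compact metric spaces, the dimension of the source is at most that of the target plus the largest dimension of a fibre \cite[Ch.\,VI]{HW}. With \eqref{eq:base}, this bounds the dimension of each compact subset of $\Uc$ by $n+2m$. An arbitrary compact subset of $\Mc$ is a finite union of compact sets of this kind, and so is finite-dimensional.

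If $n=m=0$, then $\Uc$ is a single fibre $\Phi$ and $\mathcal F$ is discrete. As $\Phi\to\mathcal F/\mathcal G$ is continuous and injective, $T$ is isolated. \qed

\appendix
\section{Proof of Proposition \ref{prop:vis}}\label{app}

Suppose that $Z(K^{(i)};\Sigma)=Z(\Sigma)$ for all $i$ and all $a\times b$ tori $\Sigma$ with $a,b\ge5$. We will contradict the familiar second-order shift of the ground state energy under a relevant perturbation, cf.\ \cite{Ca}.

\medskip\noindent
\emph{Step 1: expansion to second order.}
By Steps 2--4 in the proof of Theorem \ref{thm:rg}, the spectrum of $R_1$ outside the disc of radius $1/4$ is that of $\Lambda$. So there is an invariant splitting $\Bc=\Bc_u\oplus\Bc_c\oplus\Bc_s$. The first two summands consist of single-cell activities, and $\loc$ maps them isomorphically to $V_u$ and $V_c$. The powers of $R_1$ are bounded on $\Bc_c\oplus\Bc_s$.

Put $t_i=\|K^{(i)}\|$. We have
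\[
 K^{(i)}=R_1^jK^{(i+j)}+\sum_{l=1}^jR_1^{l-1}(R-R_1)K^{(i+l)},\qquad t_{i+l}\le(1+\kappa)^{-l}t_i .
\]
Letting $j\to\infty$ shows that the component of $K^{(i)}$ in $\Bc_c\oplus\Bc_s$ is $O(t_i^2)$. Along a subsequence, $K^{(i)}/t_i$ therefore converges to a non-zero $\phi\in\Bc_u$.

Let $l_\Sigma$ and $q_\Sigma$ be the linear and quadratic parts of $Z(K;\Sigma)/Z(\Sigma)$. Our assumption gives $l_\Sigma(\phi)=0$ and $l_\Sigma(K^{(i)}/t_i^2)\to-q_\Sigma(\phi)$. The components of $K^{(i)}/t_i^2$ in $\Bc_c\oplus\Bc_s$ are bounded, so along a subsequence they converge weakly on every polymer. The functions $\Sigma\mapsto l_\Sigma(\chi)$ with $\chi\in\Bc_u$ form a finite-dimensional space, which is closed under pointwise limits. Hence there is $W\in\Bc$ such that
\begin{equation}\label{eq:second}
 l_\Sigma(\phi)=0,\qquad q_\Sigma(\phi)+l_\Sigma(W)=0\qquad\text{for all rectangular tori }\Sigma .
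\end{equation}

\medskip\noindent
\emph{Step 2: passage to the cylinder.}
Let $a=5L^k$, and let $b\to\infty$ through multiples of $L^k$. We claim that $\mathcal E_a(W)=\lim l_\Sigma(W)/(ab)$ exists and equals $\mathrm{const}+O(a^{-2})$.

First take $a=5$. Either $b\le|X|+3$, or the polymer $X$ lies in a band of at most $|X|$ rows whose complement is a flat cylinder. In both cases Lemma \ref{lem:stab} and (A3) bound the normalised expectation of $W(X)$ by $C^{|X|}\|W(X)\|$, uniformly in $b$. At most $C^N$ polymers of size $N$ contain a given cell. So for $\Gamma$ large, dominated convergence shows that $\mathcal E_5$ exists and is a bounded functional on $\Bc$.

Theorem \ref{thm:rg}\,(a) now gives $\mathcal E_a(W)=L^{-2k}\mathcal E_5(R_1^kW)$. On $\Bc_s$ this is $O(a^{-2})$. On single-cell activities $\mathcal E_a$ is the expectation $\langle\,\cdot\,\rangle_a$ of one observable, and Lemma \ref{lem:disc}\,(ii) applies. This proves the claim.

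Write $\phi_y$ for the value of $\phi$ on the cell at $y$, and put $G_a(y)=\langle\phi_0\phi_y\rangle_a$ for cells $y$ disjoint from the cell at $0$. The first equation in \eqref{eq:second} gives $\langle\phi_0\rangle_a=0$. By the spectral gap, the two-point function therefore decays exponentially along the torus, uniformly in $b$. Dividing the second equation by $ab$ and letting $b\to\infty$ gives
\begin{equation}\label{eq:sumrule}
 \sum_yG_a(y)=\mathrm{const}+O(a^{-2}),\qquad a=5L^k\to\infty .
\end{equation}

\medskip\noindent
\emph{Step 3: the asymptotics of the sum.}
By Lemma \ref{lem:disc}\,(ii), $\phi_0$ has no vacuum component in the unit disc. Since $\loc\,\phi\ne0$, its lowest non-zero component is a field $O\in V$ of dimension $0<\Delta<2$. Both weights of $O$ are $\Delta/2<1$, so $O$ is primary. In a disc of radius $t\ge1$, the observable $t^\Delta\phi_0$ is bounded, and it tends to $O$ as $t\to\infty$.

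Represent $y$ in the strip $|\mathrm{Re}\,y|\le a/2$. When $|y|$ and $a$ are large, surround the two insertions by discs of radius $\min(|y|,a)/10$. After rescaling, their complement belongs to a compact family of world sheets, up to a long annulus or cylinder. Conformal covariance of $O$ gives, for $\omega\neq0$ in the strip $|\mathrm{Re}\,\omega|<1/2$,
\[
 a^{2\Delta}G_a(y)\to\|O\|^2\,\Big|\frac{\pi}{\sin\pi\omega}\Big|^{2\Delta}\quad\text{as }y/a\to\omega,
 \qquad |y|^{2\Delta}G_\infty(y)\to\|O\|^2\quad\text{as }y\to\infty .
\]
We also obtain, for some $\nu>0$,
\begin{align*}
 |G_a(y)|&\le C|y|^{-2\Delta}e^{-\nu|y|/a},\\
 |G_a(y)-G_\infty(y)|&\le C|y|^{-2\Delta}(|y|/a)^2\qquad(|y|\le a/100).
\end{align*}
The first bound uses $\langle\phi_0\rangle_a=0$ and the spectral gap. The second is Lemma \ref{lem:disc}\,(ii) applied to $\phi_0\phi_y$ in the disc of radius $2|y|$.

If $\Delta<1$, dominated convergence shows that $\sum_yG_a(y)$ grows like a positive multiple of $a^{2-2\Delta}$. If $\Delta=1$, the same bounds show that it grows like $2\pi\|O\|^2\log a$. Both contradict \eqref{eq:sumrule}.

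If $1<\Delta<2$, then $\sum_yG_\infty(y)$ converges, and dominated convergence gives
\begin{equation}\label{eq:asym}
 \sum_yG_a(y)-\sum_yG_\infty(y)=a^{2-2\Delta}\big(\|O\|^2I(\Delta)+o(1)\big),
\end{equation}
where
\[
 I(\Delta)=\int_{\mathbb C}\Big(\mathbf 1_{|\mathrm{Re}\,\omega|<1/2}\,\Big|\frac{\pi}{\sin\pi\omega}\Big|^{2\Delta}-|\omega|^{-2\Delta}\Big)\,d^2\omega .
\]
Splitting the subtracted term at $|\omega|=1$ shows that $I(\Delta)$ is the analytic continuation, from $0<\Delta<1$, of the integral of the first term alone. Substitute $w=e^{2\pi i\omega}$ and put $\Upsilon(x)=\mathit{\Gamma}(x)/\mathit{\Gamma}(1-x)$, with $\mathit{\Gamma}$ Euler's function. The complex beta integral \cite{DF}
\[
\int_{\mathbb C}|w|^{2p-2}|1-w|^{2q-2}\,d^2w=\pi\,\Upsilon(p)\Upsilon(q)\Upsilon(1-p-q)\qquad(p,q>0,\ p+q<1)
\]
then yields
\[
 I(\Delta)=\pi(2\pi)^{2\Delta-2}\,\Upsilon(\Delta/2)^2\,\Upsilon(1-\Delta).
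\]
This is non-zero for $1<\Delta<2$. Since $-2<2-2\Delta<0$, equation \eqref{eq:asym} again contradicts \eqref{eq:sumrule}. \qed

\end{document}
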